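# Chern–Simons theory for supergroups as a topological quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct three-dimensional TQFTs for Chern–Simons theory with gauge supergroup of type $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $D(2,1;\alpha)$, $F(4)$ or $G(3)$, equivalently for B-twisted non-abelian Gaiotto–Witten theory. The construction works at all but finitely many levels satisfying the expected parity condition. The state spaces are finite-dimensional, and the values on links in $S^3$ are the renormalized quantum supergroup polynomials at a root of unity. The main tool is a generalization of semisimplification. It turns any indecomposable object of a finite ribbon category into a projective object of a new finite ribbon category, which is modular up to fermions.

## 1. Introduction

### 1.1. The problem and previous results

The B-twist of a Gaiotto–Witten theory with linear matter is Chern–Simons theory for a Lie supergroup [GW, KS, MW]. For an ordinary compact group, the mathematical form of Chern–Simons theory is the Reshetikhin–Turaev TQFT [RT, AP]. Its values on links in $S^3$ are the $U_q(\mathfrak g)$ link polynomials at a root of unity.

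For a supergroup, the problem is to find a TQFT that gives in the same way the renormalized link polynomials [GPT] of $U_q(\mathfrak g)$, for example the coloured Links–Gould polynomials. To our knowledge, the best previous results are the following.

* Geer and Young [GY] solved the problem for $\mathfrak{gl}(1|1)$. Garner, Geer and Young [GGY] treated supergroups with abelian even part, and posed the non-abelian case.
* For $\mathfrak{sl}(2|1)$, Anghel, Geer and Patureau-Mirand [AGP] extended the link polynomials to 3-manifold invariants. They conjectured that their category for $\mathfrak{sl}(m|n)$ is relative modular, and hence gives a TQFT. Geer, Patureau-Mirand and Rupert [GPR] disproved that conjecture. They noted that the existence of a TQFT was open even for $\mathfrak{sl}(2|1)$.
* There are TQFTs built on the projective modules of small or unrolled quantum supergroups [Ha, AGP, LS, PY]. For non-abelian even part these are different theories, of ADO or Hennings type. Their admissible colours are not the deformations of the typical modules of the supergroup.

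### 1.2. Results

Tensor categories are as in [EGNO], over $\mathbb C$ unless stated otherwise. Tensor ideals are ideals of morphisms. The Müger centre $\mathcal C'$ of a braided category $\mathcal C$ consists of its transparent objects.

We give $\mathrm{sVec}$ the trivial twist, so the odd line $\Pi$ has $c_{\Pi,\Pi}=-1$ and $\dim\Pi=-1$. A finite ribbon category is *modular over* $\mathrm{sVec}$ if its Müger centre is this ribbon category. "Almost all" means all but finitely many.

Let $\mathfrak g$ be a finite direct sum of reductive Lie algebras and of superalgebras
$$\mathfrak{gl}(m|n),\quad \mathfrak{sl}(m|n)\ (m\ne n),\quad \mathfrak{osp}(m|2n),\quad D(2,1;\alpha)\ (\alpha\in\mathbb Q),\quad F(4),\quad G(3).$$
Let $G$ be any connected complex supergroup with Lie superalgebra $\mathfrak g$ and reductive even part. Write $\mathbb T$, $\mathbb X$, $W$, $\rho$ for a maximal torus, its character lattice, the Weyl group and the Weyl vector. Fix a non-degenerate invariant form on $\mathfrak g$ whose dual form $(\ ,\ )$ is integral on $\mathbb X$. Let $\mathcal U$ be the ribbon category, over $\mathbb C(v)$, of finite-dimensional $\mathbb X$-graded $U_v(\mathfrak g)$-supermodules and even maps.

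Call a root of unity $\zeta$ **even** if
$$\zeta^{(\nu,\nu+2\rho)}=1\quad\text{for all }\nu\in\mathbb X\text{ such that }\zeta^{2(\nu,\mathbb X)}=1 .$$
Every root of unity of odd order satisfies this condition.

In physical terms, let $\kappa$ be an invariant form that is integral on $\mathbb X^\vee$, and let $(\ ,\ )=d\kappa^\vee$. The shifted level $k\kappa$ corresponds to $\zeta=e^{\pi i/dk}$. Evenness then says that $k\kappa(\gamma,\gamma)+2\rho(\gamma)\in2\mathbb Z$ for all $\gamma\in\mathbb X^\vee$. For abelian even part, this is the evenness of the effective metric assumed in [GGY]. For $U(m|n)$ it says that $k\equiv m+n+1 \pmod 2$.

Let $V\in\mathcal U$ be simple and strongly typical: its highest weight $\lambda$ satisfies $(\lambda+\rho,\alpha)\neq0$ for all odd roots $\alpha$. Let $S$ be any finite set of objects of $\mathcal U$ containing $V$. Suppose that $K$ is a framed oriented $S$-coloured link with a $V$-coloured component. Cutting that component open gives a scalar $\langle K\rangle\in\mathbb C(v)$, the renormalized link polynomial.

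**Theorem A.** *For almost all even roots of unity $\zeta$ there is a finite ribbon category $\mathcal M=\mathcal M(G,\zeta)$, modular over $\mathrm{sVec}$, with objects $\bar X$ for $X\in S$, such that:*

1. *$\dim\operatorname{Hom}_{\mathcal M}(\bar X,\bar Y)=\dim\operatorname{Hom}_{\mathcal U}(X,Y)$ for $X,Y\in S$, and $\bar V$ is simple and projective.*
2. *The TQFT attached to $\mathcal M$ by Theorem C satisfies*
$$Z(S^3,K)=c\,\langle K\rangle|_{v=\zeta}$$
*for all links $K$ as above, with $c\ne0$ independent of $K$.*
3. *$\mathcal M$ is not semisimple if $\mathfrak g$ has an isotropic root.*
4. *Any two choices of $(V,S)$ give equivalent categories $\mathcal M$ for almost all $\zeta$.*

The proof rests on two general theorems. Call a braided tensor category *of finite type* if it has an exact braided tensor functor to a finite braided tensor category.

**Theorem B.** *Let $\mathcal A$ be a ribbon tensor category of finite type. Let $\mathcal T\subset\mathcal A$ be a full monoidal subcategory closed under duals, direct sums and summands. Let $V\in\mathcal T$ be indecomposable, and let $\mathcal J_V$ be the largest tensor ideal of $\mathcal T$ not containing $\mathrm{id}_V$.*

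1. *There is a ribbon tensor category $\mathcal C$ with enough projectives and a ribbon functor $F:\mathcal T\to\mathcal C$ with kernel $\mathcal J_V$. It identifies the summands of the objects $V\otimes X$ of $\mathcal T/\mathcal J_V$ with the projectives of $\mathcal C$. The category $\mathcal C$ is the abelian envelope of $\mathcal T/\mathcal J_V$.*
2. *There is an object $Y\in\mathcal C$ such that every simple object is a quotient of $Y\otimes E$ for some $E\in\mathcal C'$.*
3. *Suppose that $\mathcal T$ contains a transparent copy of $\mathrm{sVec}$. Then the de-equivariantization $\mathcal M$ of $\mathcal C$ by its transparent objects of trivial twist is a finite ribbon category. If the twist is trivial on $\mathcal C'$, then $\mathcal M$ is modular over $\mathrm{sVec}$. Otherwise $\mathcal M'\simeq\mathrm{sVec}\boxtimes\operatorname{Rep}(\mathbb Z/2)$.*

For $V=\mathbf 1$ this is semisimplification followed by modularization [Br, Mü].

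**Theorem C.** *A finite ribbon category that is modular over $\mathrm{sVec}$ is unimodular and twist non-degenerate. Its renormalized Lyubashenko invariant $Z$ extends to a symmetric monoidal functor from admissible cobordisms to finite-dimensional super vector spaces.*

Theorem B has a second application. Coulembier, Etingof and Ostrik [CEO] attached a tensor category $\mathcal C(\mathfrak g,e,l,q)$ to each distinguished nilpotent orbit of a simple Lie algebra. It is the abelian envelope of a quotient of the category of tilting modules. Ostrik and Utiralova [OU, §1.3] expect that such categories exist for all orbits and are equivariantizations of finite tensor categories.

Modules over Lusztig's quantum group form a category of finite type, by restriction to the small quantum group. Take $V$ to be an indecomposable tilting module in the cell of $e$. Theorem B then gives their expectation, with supergroups allowed.

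**Corollary D.** *The category $\mathcal C(\mathfrak g,e,l,q)$ exists for every nilpotent $e$, and $\mathcal C(\mathfrak g,e,l,q)\boxtimes\mathrm{sVec}$ has a finite de-equivariantization.*

### 1.3. Scope and credits

We do not make the finite set of excluded levels explicit, and we do not classify the simple objects of $\mathcal M(G,\zeta)$. We treat neither background flavour connections, nor spin TQFTs, nor derived refinements.

Section 2 exploits a linear relation among permutation braids. This idea is due to Etingof and Penneys [EP], and McRae [Mc] has extended their rigidity theorem. For symmetric categories see also O'Sullivan [OS]. Section 3 follows the construction of tensor categories from splitting ideals in [BEO]. Section 6 follows [BHMV, DGGPR], with the additions needed for the transparent object $\Pi$.

## 2. A splitting lemma

Let $B_n$ be the braid group with generators $s_1,\dots,s_{n-1}$, and let $b_w\in B_n$ be the positive lift of $w\in S_n$.

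Call an object $X$ of a linear braided category *moderate* if, for some $n$, the $n!$ operators $b_w$ on $X^{\otimes n}$ are linearly dependent. This property passes to summands and to images under linear braided functors. In a tensor category it also passes to subquotients. In a category of finite type all objects are moderate, because $\dim\operatorname{End}(X^{\otimes n})$ grows at most exponentially.

**Lemma 2.1.** *Let $V$ be an object of a linear braided category such that every non-zero tensor ideal contains $\mathrm{id}_V$. If $X$ is moderate, then for each $f:X\to Y$ there is a morphism $g$ with*
$$(\mathrm{id}_V\otimes f)\,g\,(\mathrm{id}_V\otimes f)=\mathrm{id}_V\otimes f .$$

*Proof.* Assume $f\neq0$. Call $h:A\to B$ *good* if
$$h\otimes f=(\mathrm{id}_B\otimes f)\,g\,(\mathrm{id}_A\otimes f)$$
for some $g:A\otimes Y\to B\otimes X$. Good morphisms are stable under linear combinations, composition with arbitrary morphisms, and tensoring on the left. By the braiding they form a tensor ideal. It therefore suffices to find one non-zero good morphism.

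Choose $n$ minimal such that $xf^{\otimes(n+1)}=0$ for some non-trivial formal linear combination $x$ of the $b_w$, $w\in S_{n+1}$. Then $n\ge1$. Put $d_i=s_ns_{n-1}\cdots s_i$ and $d_{n+1}=1$. Write $x=\sum_i x_id_i$, where each $x_i$ is a combination of the $b_u$, $u\in S_n$. Let $j$ be the largest index with $x_j\ne0$. By minimality, $h=x_jf^{\otimes n}$ is non-zero.

For $i<k\le n$ we have $d_is_k=s_{k-1}d_i$. Hence $d_id_j^{-1}\in B_ns_nB_n$ for $i<j$. Braids commute with tensor powers of $f$, so $xd_j^{-1}f^{\otimes(n+1)}=0$. This expresses $h\otimes f$ as a linear combination of morphisms $as_nb\,f^{\otimes(n+1)}$ with $a,b\in B_n$. By naturality of the braiding, such a morphism equals
$$(\mathrm{id}\otimes f)\,(a\otimes \mathrm{id}_X)\,(f^{\otimes(n-1)}\otimes c_{X,Y})\,(b\otimes \mathrm{id}_Y)\,(\mathrm{id}\otimes f).$$
So $h$ is good. ∎

In an additive idempotent complete category, the conclusion says that $\mathrm{id}_V\otimes f$ is *split*: it is a direct sum of an isomorphism and a zero map.

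## 3. The abelian envelope

Let $\mathcal K$ be a linear, additive, idempotent complete ribbon category with finite-dimensional Hom spaces, all of whose objects are moderate. Let $V\ne0$ be an object such that every non-zero tensor ideal contains $\mathrm{id}_V$.

Let $\mathcal P$ consist of the summands of the objects $V\otimes X$. It is closed under duals, since $V^*$ is a summand of $V^*\otimes V\otimes V^*$. Let $\widehat{\mathcal P}\supset\mathcal P$ be the abelian category of linear functors from $\mathcal P^{\mathrm{op}}$ to vector spaces. Put $FX=\operatorname{Hom}(-,X)|_{\mathcal P}$.

**Proposition 3.1.** *The finite length objects of $\widehat{\mathcal P}$ form a ribbon tensor category $\mathcal C(\mathcal K)$ with enough projectives, and its projectives are $\mathcal P$. The functor $F:\mathcal K\to\mathcal C(\mathcal K)$ is a faithful ribbon functor. It is bijective on $\operatorname{Hom}(P,X)$ for $P\in\mathcal P$.*

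*Proof.* The last assertion is Yoneda's lemma.

*Monoidal structure.* The tensor product of $\mathcal P$ extends to a product on $\widehat{\mathcal P}$ that preserves colimits in each variable (Day convolution). The braiding and twist extend as well. For $P,Q\in\mathcal P$ we have $(M\otimes P)(Q)=M(Q\otimes P^*)$, because both sides preserve colimits in $M$ and agree on $\mathcal P$. So $-\otimes P$ is exact, and the natural map $FX\otimes FY\to F(X\otimes Y)$ is invertible for $Y\in\mathcal P$.

Let $e:B=V^*\otimes V\to\mathbf 1$ be the evaluation. Since $\mathrm{id}_V\otimes e$ has a section, the complex
$$B\otimes B\xrightarrow{\,e\otimes \mathrm{id}-\mathrm{id}\otimes e\,}B\xrightarrow{\,e\,}\mathbf 1\to0$$
becomes split exact after tensoring with any object of $\mathcal P$. Hence
$$F(B\otimes B\otimes Y)\to F(B\otimes Y)\to FY\to0$$
is exact for all $Y\in\mathcal K$.

It follows that $FY$ is finitely presented, that $FX\otimes FY\cong F(X\otimes Y)$ for all $X,Y$, and that $F\mathbf 1$ is a unit object. Also $M\otimes B\to M$ is always an epimorphism, so the exact functor $-\otimes V$ is faithful.

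*Finite length.* By Lemma 2.1, $M\otimes V\in\mathcal P$ for every finitely presented $M$. So if $N\subset P$ is finitely generated, then $N\otimes V$ is a summand of $P\otimes V$. Strict chains of such $N$ therefore have length at most $\dim\operatorname{End}(P\otimes V)$. Thus $P$ has finite length, and the finitely presented objects are exactly those of finite length.

*Rigidity.* Every short exact sequence in $\mathcal C(\mathcal K)$ splits after tensoring with $V$. As $-\otimes V$ is exact and faithful, the tensor product of $\mathcal C(\mathcal K)$ is biexact. The cokernel of a morphism $f$ of $\mathcal P$ therefore has the dual $\ker f^*$. The ribbon identities pass from $\mathcal P$ to its quotients.

*The unit is simple.* Let $0\ne N\subset\mathbf 1$. The morphisms $f$ of $\mathcal K$ with $Ff\otimes\mathrm{id}_{\mathbf 1/N}=0$ form a tensor ideal. It contains every map $P\to\mathbf 1$ with image in $N$, so it contains $\mathrm{id}_V$. Hence $\mathbf 1/N=0$.

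Finally, $\ker F$ does not contain $\mathrm{id}_V$, so it is zero. ∎

**Proof of Theorem B(1).** The ring $\operatorname{End}(V)$ is local. So a sum of tensor ideals not containing $\mathrm{id}_V$ does not contain $\mathrm{id}_V$. This shows that $\mathcal J_V$ exists, and so does the analogous ideal $\widetilde{\mathcal J}$ of $\mathcal A$.

The quotient $\mathcal A/\widetilde{\mathcal J}$ is idempotent complete, since idempotents lift in finite-dimensional algebras. Proposition 3.1 gives a ribbon functor
$$F:\mathcal A\to\widetilde{\mathcal C}:=\mathcal C(\mathcal A/\widetilde{\mathcal J}),$$
which need not be exact.

Let $\mathcal C\subset\widetilde{\mathcal C}$ be the tensor subcategory of subquotients of the objects $FX$, $X\in\mathcal T$. If $N$ is a subquotient of $FX$, then $N\otimes FV$ is a summand of $F(X\otimes V)$. So $N$ is a quotient of the projective object $F(X\otimes V\otimes V^*)$. This identifies the projectives of $\mathcal C$.

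Clearly $\ker F|_{\mathcal T}\subset\mathcal J_V$. Conversely, let $f$ be a morphism of $\mathcal T$ with $Ff\ne0$. By duality we may assume that its target is $\mathbf 1$. Then $F(\mathrm{id}_V\otimes f)$ is an epimorphism onto $FV$, so it has a section $Fg$. The endomorphism $(\mathrm{id}_V\otimes f)g$ of $V$ is not nilpotent, hence it is invertible. So $f\notin\mathcal J_V$.

We use the criterion recalled in [CEO, §1.1]. A faithful tensor functor is an abelian envelope if two conditions hold. First, every object is a quotient of some $FX$. Second, every map $FX\to FY$ comes from the source after precomposition with some epimorphism $Fq$. The first condition was shown above. The second holds with $q=e\otimes\mathrm{id}_X$. ∎

## 4. Finiteness over the Müger centre

In a braided tensor category, let
$$a_{A,Y}=(\mathrm{ev}_A\otimes\mathrm{id}_Y)(\mathrm{id}_{A^*}\otimes c_{Y,A}c_{A,Y}):A^*\otimes A\otimes Y\to Y .$$

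**Lemma 4.1.** *If $\mathcal A$ is of finite type, there are an object $\bar L\in\mathcal A$ and morphisms $i_A:A^*\otimes A\to\bar L$ and $a_Y:\bar L\otimes Y\to Y$ such that $a_{A,Y}=a_Y(i_A\otimes\mathrm{id}_Y)$ for all $A,Y$.*

*Proof.* The maps $a_{A,Y}$ are dinatural in $A$. They define maps $L\to Y\otimes Y^*$ from the coend $L=\int^AA^*\otimes A\in\operatorname{Ind}\mathcal A$. Let $K_Y$ be the kernel, so that $K_{Y\oplus Y'}=K_Y\cap K_{Y'}$.

Apply an exact braided tensor functor to a finite category. The map $L\to Y\otimes Y^*$ then factors through the coend of that category, which has finite length. Exact tensor functors are faithful, so the lengths of the objects $L/K_Y$ are bounded. Hence there is a smallest $K_Y$. Take $\bar L=L/K_Y$ for this $Y$. ∎

For $Y\in\mathcal C$, let $Y^+$ and $Y^-$ be the objects of the Drinfeld centre $\mathcal Z(\mathcal C)$ with half-braidings $c_{Y,A}$ and $c_{A,Y}^{-1}$ respectively. Let $\mathcal D\subset\mathcal Z(\mathcal C)$ consist of the subquotients of the objects $Y_1^+\otimes Y_2^-$. It is closed under sums, products and duals, so it is a tensor category.

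**Proof of Theorem B(2).** Fix a projective $P\in\mathcal C$ with an epimorphism $P\to\mathbf 1$. Call a pair $(D,u)$ *cyclic* if $D\in\mathcal D$, $u:P\to D$ is a morphism of $\mathcal C$, and the image of $u$ generates $D$ as an object of $\mathcal Z(\mathcal C)$.

*Step 1: cyclic pairs have bounded length in $\mathcal C$.* For $(D,\sigma)\in\mathcal Z(\mathcal C)$ put
$$r_A=(\mathrm{ev}_A\otimes\mathrm{id})(\mathrm{id}\otimes\sigma_A):A^*\otimes D\otimes A\to D .$$
A $\mathcal C$-subobject of $D$ is a subobject in $\mathcal Z(\mathcal C)$ exactly when it is stable under all $r_A$. Moreover $r_{A\otimes B}=r_B(\mathrm{id}\otimes r_A\otimes\mathrm{id})$. So a $\mathcal C$-subobject $N$ generates $\sum_Ar_A(A^*\otimes N\otimes A)$. By dinaturality it suffices to take $A\in F(\mathcal T)$, because every object of $\mathcal C$ is a quotient of such an object.

For $D=Y_1^+\otimes Y_2^-$, the hexagon identity gives
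$$r_A\circ(\mathrm{id}_{A^*}\otimes c_{A,D})=a_{A,Y_1}\otimes\mathrm{id}_{Y_2}.$$
Suppose that $Y_1,Y_2\in F(\mathcal T)$, and apply $F$ to Lemma 4.1. We find that the subobject generated by a map $P\to Y_1^+\otimes Y_2^-$ lies in the image of a map from $F\bar L\otimes P$. Its length is thus at most the length of $F\bar L\otimes P$ in $\widetilde{\mathcal C}$.

A general $D\in\mathcal D$ is a subquotient of such an object $Y_1^+\otimes Y_2^-$. Since $P$ is projective, $u$ lifts. The same bound follows for all cyclic pairs.

*Step 2: $\mathcal D$ has a projective object.* Choose a cyclic pair $(Q,u)$ of maximal length. Let $D\in\mathcal D$ and $w:P\to D$. The subobject of $Q\oplus D$ generated by $(u,w)$ maps onto $Q$. By maximality this map is an isomorphism. So $w$ factors through $u$, and it does so uniquely. That is,
$$\operatorname{Hom}_{\mathcal D}(Q,D)=\operatorname{Hom}_{\mathcal C}(P,D).$$
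Thus $Q$ is projective in $\mathcal D$, and hence also injective [EGNO, Prop. 6.1.3]. It is a subquotient of some $Y^+\otimes Y_2^-$, so it is a direct summand of that object.

*Step 3.* Let $X\in\mathcal C$ be simple. Then
$$\operatorname{Hom}_{\mathcal D}(Q,X^+\otimes(X^*)^-)=\operatorname{Hom}_{\mathcal C}(P,X\otimes X^*)\ne0 .$$
So there is a non-zero morphism $Y^+\otimes Y_2^-\to X^+\otimes(X^*)^-$ in $\mathcal D$. By duality there is a non-zero morphism
$$(Y_2\otimes X)^-\to(Y^*\otimes X)^+ .$$
On its image $E$ the two half-braidings agree, so $E$ is transparent. The inclusion $E\subset Y^*\otimes X$ gives a non-zero map $Y\otimes E\to X$. ∎

## 5. De-equivariantization

**Proof of Theorem B(3).** The objects of the symmetric tensor category $\mathcal C'$ are moderate, so each is killed by a Schur functor. By Deligne's theorem [De], $\mathcal C'$ has a super fibre functor; see [Co, §6] for categories that are not finitely generated. As $\mathcal C'$ contains $\mathrm{sVec}$, it is the category $\mathrm{sRep}(H)$ of all finite-dimensional super-representations of an affine supergroup scheme $H$.

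On $\mathcal C'$ the twist is a monoidal automorphism of the identity. The identity $\theta_{E^*}=\theta_E^*$ forces $\theta^2=1$. So the twist is given by a central element $z\in H(\mathbb C)$ with $z^2=1$.

Let $R=\mathcal O(H/\langle z\rangle)$. It is a commutative algebra in $\operatorname{Ind}\mathcal C'$ with trivial twist. We use three standard properties of this algebra:

* the finite length $R$-modules in $\operatorname{Ind}\mathcal C'$ form the category $\mathrm{sRep}\langle z\rangle$, with $E\otimes R$ corresponding to the restriction of $E$;
* in particular, $R$ is simple as a module over itself;
* $\operatorname{Hom}(E,R)$ is the dual of the even $z$-invariant part of $E$.

The $R$-modules in $\operatorname{Ind}\mathcal C$ form a braided category with a twist. By definition, $\mathcal M$ is its subcategory of finite length modules.

*$\mathcal M$ is a ribbon tensor category.* Let $\mathcal K$ consist of the summands of the free modules $X\otimes R$, $X\in\mathcal C$. It is a ribbon category with moderate objects. We have
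$$\operatorname{Hom}_R(X_1\otimes R,X_2\otimes R)=\operatorname{Hom}(X_2^*\otimes X_1,R).\tag{5.1}$$
This space is finite-dimensional, because maps to $R$ factor through the largest transparent quotient.

A non-zero tensor ideal of $\mathcal K$ contains a non-zero map to $R$, which is an epimorphism. This map splits after tensoring with the projective module $\bar V=FV\otimes R$. So the ideal contains $\mathrm{id}_{\bar V}$, and Proposition 3.1 applies to $(\mathcal K,\bar V)$.

The corresponding category $\mathcal P$ consists of the summands of the modules $P\otimes R$ with $P\in\mathcal C$ projective. These are compact projective generators of the category of $R$-modules. Hence $\widehat{\mathcal P}$ is that category, with its tensor product, and $\mathcal M=\mathcal C(\mathcal K)$.

*The Müger centre.* The double braiding of $N\in\mathcal M$ with $X\otimes R$ is the double braiding of $N$ with $X$ in $\operatorname{Ind}\mathcal C$. So $N$ is transparent exactly when it lies in $\operatorname{Ind}\mathcal C'$. Thus $\mathcal M'=\mathrm{sRep}\langle z\rangle$, as claimed.

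*Finiteness.* A simple $N\in\mathcal M$ is a quotient of $X\otimes R$ for some simple $X\in\mathcal C$. By part (2) it is a quotient of $(Y\otimes R)\otimes_R(E\otimes R)$ with $E$ transparent. Now $E\otimes R$ lies in $\mathcal M'$, which is semisimple with at most four simple objects. So $N$ is a quotient of one of at most four fixed objects of finite length. Hence $\mathcal M$ has finitely many simple objects. It has enough projectives, so it is finite. ∎

## 6. The TQFT

In this section $\mathcal M$ is a finite ribbon category that is modular over $\mathrm{sVec}$. Let $\pi:P_{\mathbf 1}\to\mathbf 1$ be the projective cover of the unit.

### 6.1. The integral

The coend $L=\int^AA^*\otimes A$ is a Hopf algebra in $\mathcal M$. The maps $a_{A,Y}$ give an action $a_Y:L\otimes Y\to Y$, which corresponds to a Hopf pairing $\omega:L\otimes L\to\mathbf 1$. The centre $\mathcal Z(\mathcal M)$ is the category of $L$-modules, and $L$ acts on $Y_1^+\otimes Y_2^-$ by $a_{Y_1}\otimes\mathrm{id}$. See [Ly, Ma].

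Let $\Lambda:I\to L$ be a non-zero right integral, so $I$ is invertible and $m(\Lambda\otimes\mathrm{id})=\Lambda\otimes\varepsilon$. Put
$$\eta_Y=a_Y(\Lambda\otimes\mathrm{id}_Y).$$
This is the effect of a $\Lambda$-coloured circle around a $Y$-coloured strand. It factors through $I\otimes Y_0$, where $Y_0$ is the largest quotient of $Y$ on which $L$ acts by $\varepsilon$. This quotient is transparent, so it lies in $\mathrm{sVec}$. In particular, *a $\Lambda$-coloured circle absorbs twists of the strand it encircles*.

Let $\tau_\pm:L\to\mathbf 1$ correspond to $\theta^{\pm1}$.

**Lemma 6.1.** *We have $\eta\ne0$ and $I\cong\mathbf 1$, and the scalars $\Delta_\pm=\tau_\pm\Lambda$ are non-zero.*

*Proof.* Define $\mathcal D\subset\mathcal Z(\mathcal M)$ as in §4. The subcategories $\mathcal M^+$ and $\mathcal M^-$ are each other's centralizers. So the centralizer of $\mathcal D$ is $\mathcal M^+\cap\mathcal M^-=\mathrm{sVec}$.

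In a non-degenerate finite braided tensor category such as $\mathcal Z(\mathcal M)$, a tensor subcategory closed under subquotients equals its double centralizer [Sh2, Thm. 4.9]. So $\mathcal D$ is the centralizer of $\Pi$. This is a direct summand of $\mathcal Z(\mathcal M)$, because the double braiding with $\Pi$ is a natural involution. Hence $\mathcal D$ contains the projective cover $Q$ of the unit of $\mathcal Z(\mathcal M)$.

The free module $L\otimes P_{\mathbf 1}$ is projective and maps onto the unit by $\varepsilon\otimes\pi$. So $Q$ is a summand of it on which $\varepsilon\otimes\mathrm{id}$ is non-zero. The integral acts on $L\otimes P_{\mathbf 1}$ by $\Lambda\otimes\varepsilon\otimes\mathrm{id}$, hence non-trivially on $Q$. It acts on $Y_1^+\otimes Y_2^-$ by $\eta_{Y_1}\otimes\mathrm{id}$. Since $Q\in\mathcal D$, we get $\eta\ne0$.

Thus $\Lambda$ has non-zero image in the Hopf algebra $L/\ker\omega$, on which $\omega$ is non-degenerate [Ly]. This image is an integral, and $\omega$ turns it into a non-zero cointegral. A non-zero cointegral does not vanish on a non-zero integral [BKLT, Thm. 3.3]. Hence $\omega(\Lambda\otimes\Lambda)\neq0$.

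Now apply $\tau_+$ to $m(\Lambda\otimes\mathrm{id})=\Lambda\otimes\varepsilon$ and use $\theta_{A\otimes Y}=c_{Y,A}c_{A,Y}(\theta_A\otimes\theta_Y)$. This gives the Fenn–Rourke identity
$$\omega(\Lambda_+\otimes\mathrm{id})=\tau_+\Lambda\otimes\tau_-,\qquad\text{where }\Lambda_+=(\tau_+\otimes\mathrm{id})\Delta\Lambda .$$
Evaluate it on $\Lambda$. The second circle absorbs the twist on the first, so
$$\omega(\Lambda\otimes\Lambda)=\tau_+\Lambda\otimes\tau_-\Lambda .$$
The maps $\tau_\pm\Lambda:I\to\mathbf 1$ are therefore non-zero, and $I\cong\mathbf 1$. ∎

So $\mathcal M$ is twist non-degenerate. It is unimodular, since this is equivalent to $I\cong\mathbf 1$ [Sh1]. Hence its projectives carry a modified trace $t$, unique up to scale. The pairings $\operatorname{Hom}(X,P)\times\operatorname{Hom}(P,X)\to\mathbb C$ defined by $t$ are non-degenerate [GKP].

Among indecomposable projectives, $\eta$ can be non-zero only on $P_{\mathbf 1}$ and on $P_\Pi=P_{\mathbf 1}\otimes\Pi$. Also $\eta_{P_\Pi}=\eta_{P_{\mathbf 1}}\otimes\mathrm{id}$. So $\eta_{P_{\mathbf 1}}=\iota\pi$ for a non-zero map $\iota:\mathbf 1\to P_{\mathbf 1}$.

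Choose $\mathsf D$ with $\mathsf D^2=\Delta_+\Delta_-$, and scale $t$ so that $t(\iota\pi)=\mathsf D^2$.

For a projective $P$, write $\eta_P=\sum_jy_jx_j$ with $x_j:P\to E_j$, $y_j:E_j\to P$ and $E_j\in\{\mathbf 1,\Pi\}$. For $E\in\{\mathbf 1,\Pi\}$, $a:E\to P$ and $b:P\to E$, we claim that
$$\sum_{j:\,E_j=E}t_P(ax_j)\,t_P(y_jb)=\dim(E)\,\mathsf D^2\,t_P(ab).\tag{6.1}$$
Indeed, $\eta_P$ determines the tensor $\sum_{E_j=E}y_j\otimes x_j$. By additivity we may assume $P=P_E$. The two Hom spaces are then lines, and (6.1) reduces to $t(\eta_{P_E})=\dim(E)\mathsf D^2$. This holds by our normalization and the partial trace property.

### 6.2. Closed manifolds

We use the cobordism category of [DGGPR, §4.3]. Surfaces carry framed $\mathcal M$-coloured points and a Lagrangian subspace. Cobordisms carry an $\mathcal M$-coloured ribbon graph and an integer weight. A cobordism is *admissible* if each component disjoint from the incoming boundary contains an edge with projective colour.

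Let $(M,\Gamma,n)$ be closed, connected and admissible. Suppose that $M$ is obtained by surgery on a link $J\subset S^3$ with $\ell$ components and signature $\sigma$. By [DGGPR, Thm. 3.8], which holds for unimodular twist non-degenerate categories, the number
$$Z(M,\Gamma,n)=\mathsf D^{-1-\ell}(\Delta_+/\mathsf D)^{n-\sigma}\,F'(J\cup\Gamma)\tag{6.2}$$
is a topological invariant. Here $F'$ colours $J$ by $\Lambda$, cuts open a projective edge, and applies $t$. We omit weights from the notation.

We also allow $\Gamma$ to have a totally ordered set of *odd ends*: univalent vertices from which a $\Pi$-coloured edge starts.

Fix an isomorphism $\mu:\mathbf 1\to\Pi\otimes\Pi$. If $M$ is connected and has $2r$ odd ends, define $Z$ by dragging the ends, in order, to a coupon $\mu^{\otimes r}$. Since $\Pi$ is transparent with trivial twist, the paths do not matter. Since $c_{\Pi,\Pi}=-1$, the result is alternating in the order. If the number of ends is odd, put $Z=0$.

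Extend $Z$ to disconnected manifolds by requiring it to be alternating in the order of the ends and multiplicative under disjoint union. A $\Pi$-coloured edge may be cut into two consecutive odd ends, using $\mathrm{id}_\Pi=(\mu^{-1}\otimes\mathrm{id})(\mathrm{id}\otimes\mu)$. This does not change $Z$.

**Lemma 6.2.** *Let an embedded 2-sphere in a closed admissible $(M,\Gamma)$ meet $\Gamma$ in one point, on an edge with projective colour $P$. Let $M'$ be obtained by cutting along the sphere and gluing in two balls. Let $\Gamma_j$ be obtained by inserting $y_jx_j$ in the edge and cutting the new $E_j$-coloured edge. Then*
$$Z(M,\Gamma)=\mathsf D^{-1}\sum_jZ(M',\Gamma_j).$$

*Proof.* We may assume that $M$ is connected and has an even number of odd ends.

Suppose that the sphere does not separate. A surgery presentation of $(M,\Gamma)$ is then obtained from one of $M'$ by rejoining the edge and adding a 0-framed meridian of it. This inserts $\eta_P$, raises $\ell$ by one and preserves $\sigma$. The formula follows.

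Suppose that the sphere separates. Join the odd ends on each side as far as possible. The two sides then evaluate to maps $a:E\to P$ and $b:P\to E$, where $E\in\{\mathbf 1,\Pi\}$ records the common parity of the two sides. By (6.2),
$$Z(M,\Gamma)=C\,\mathsf D^{-1}t_P(ab),$$
where $C$ collects the surgery factors and the ordering sign.

We have $Z(M',\Gamma_j)=0$ if $E_j\ne E$. If $E_j=E$, then
$$Z(M',\Gamma_j)=C\,\mathsf D^{-2}\dim(E)\,t_P(ax_j)\,t_P(y_jb).$$
For $E=\Pi$, the factor $\dim E=-1$ is the sign of the transposition that reconnects the two $\Pi$-edges. Now apply (6.1). ∎

### 6.3. Proof of Theorem C

Consider the span of the admissible cobordisms $\varnothing\to\Sigma$ with odd ends. It pairs, by gluing and applying $Z$, with the admissible cobordisms $\Sigma\to\varnothing$ with odd ends. Let $\mathcal V(\Sigma)$ be its quotient by the radical of this pairing. Grade it by the parity of the number of odd ends.

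Ordinary admissible cobordisms act by gluing. So $\mathcal V$ is a functor to super vector spaces that extends $Z$, with $\mathcal V(\varnothing)=\mathbb C$.

Disjoint union, with the concatenated order on ends, gives natural associative maps
$$\mathcal V(\Sigma)\otimes\mathcal V(\Sigma')\to\mathcal V(\Sigma\sqcup\Sigma').\tag{6.3}$$
They respect the Koszul sign rule, because $Z$ is alternating. They are injective, as one sees by pairing with disjoint unions.

To prove surjectivity, let $(M,\Gamma):\varnothing\to\Sigma\sqcup\Sigma'$ be admissible, with $\Sigma$ and $\Sigma'$ non-empty.

*We may assume that $M$ is connected.* For projective $P$, the map $\pi\otimes\mathrm{id}_P$ has a section and $\iota\otimes\mathrm{id}_P$ has a retraction. A local change of $\Gamma$ therefore creates, in any component, a $P_{\mathbf 1}$-edge ending at $\pi$ or starting at $\iota$. Lemma 6.2 for $P=P_{\mathbf 1}$, read from right to left, then joins two components.

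*We may assume that $M=N\#N'$,* where $N$ and $N'$ are connected, $\partial N=\Sigma$ and $\partial N'=\Sigma'$. By the Lickorish–Wallace theorem, $M$ is obtained from $N\#N'$ by surgery on a link. By (6.2), this surgery is equivalent, up to a non-zero scalar, to colouring the link by $\Lambda$. The scalar does not depend on the closing cobordism, by the usual signature computation [DGGPR, §4.4].

Let $P_*$ be a projective generator. The map $P_*^*\otimes P_*\to L$ is onto, so $\Lambda\pi$ lifts to a map $P_{\mathbf 1}\to P_*^*\otimes P_*$. Using an edge ending at $\pi$, each $\Lambda$-coloured component can thus be replaced by an ordinary ribbon graph, as in [DGGPR, Lemma 4.5].

*Cutting.* Push a projective edge through the connected sum sphere. Fuse all strands crossing the sphere into one strand, which has projective colour. Lemma 6.2 writes our vector as a sum of disjoint unions of admissible cobordisms. So (6.3) is surjective.

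*Finite dimension.* Let $\Sigma$ be connected of genus $g$, with marked points coloured $X_1,\dots,X_n$. The same reductions show that $\mathcal V(\Sigma)$ is spanned by graphs in a handlebody. We may assume that such a graph has at most one odd end and contains a $P_{\mathbf 1}$-edge starting at $\iota$. We may also assume that it crosses each of $g$ meridian discs in one strand coloured $P_*$. Hence $\mathcal V(\Sigma)$ is a quotient of the finite-dimensional space
$$\operatorname{Hom}\big(P_{\mathbf 1}\oplus P_\Pi,\ (P_*^*\otimes P_*)^{\otimes g}\otimes X_1\otimes\dots\otimes X_n\big).\qquad∎$$

## 7. Quantum supergroups

### 7.1. Standard facts

Let $\alpha_i$ be the simple roots of $\mathfrak g$, with parities $p_i$.

**(Q1)** The subalgebras $U^\pm\subset U_v(\mathfrak g)$ are quotients of free algebras by the radical of the standard pairing. That is, they are Nichols algebras, $U^+$ having the matrix $(-1)^{p_ip_j}v^{(\alpha_i,\alpha_j)}$. The braiding of $\mathcal U$ is the composite of $\sum_\beta\Theta_\beta$, the operator $v^{(\cdot,\cdot)}$ and the super flip. Here $\Theta_\beta$ is the canonical tensor of the pairing in degree $\beta$. The pivot is $K_{2\rho}$. See [Ya, Ge].

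**(Q2)** Simple highest weight $U_v(\mathfrak g)$-modules have the same characters as their classical counterparts [Ge, Thm. 1.2]. For $\mathfrak{gl}(n|n)$ this follows by viewing it as a Levi subalgebra of $\mathfrak{sl}(n+1|n)$. So the simple objects of $\mathcal U$ correspond to the simple $G$-modules, and the typical ones obey Kac's character formula [Ka].

**(Q3)** For almost all roots of unity $\zeta$, the Nichols algebra with matrix $(-1)^{p_ip_j}\zeta^{(\alpha_i,\alpha_j)}$ is finite-dimensional [He, AA]. Let $N$ be the order of $\zeta$. The finite-dimensional $\mathbb X/N\mathbb X$-graded supermodules over its double form a finite braided pivotal tensor category $\mathcal A_\zeta$. Its structure maps are given by the same formulas.

**(Q4)** Let $\Phi_X$ be the natural endomorphism of the identity given by encircling a strand with an $X$-coloured loop. Let $x_\mu$ be the point of $\mathbb T$ given by $\nu\mapsto v^{2(\mu+\rho,\nu)}$. Consider a homogeneous vector of weight $\mu$ killed by all raising operators. The off-diagonal terms of the braiding do not contribute on it, and one obtains
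$$\Phi_X=\operatorname{sch}X(x_\mu),\qquad\theta=v^{(\mu,\mu+2\rho)} .$$
The same formulas hold in $\mathcal A_\zeta$ with $v=\zeta$. Every non-zero object of $\mathcal U$ or $\mathcal A_\zeta$ has such a vector.

### 7.2. Two lemmas

Put $\Psi=\prod_{\alpha\text{ odd}}(1-e^\alpha)$, the product over all odd roots. Strong typicality says that $\Psi(x_\lambda)\ne0$.

**Lemma 7.1.** *There is a finite set $S_0$ of simple objects of $\mathcal U$ with the following property. Let $x,y$ be points of $\mathbb T$ over a field containing $\mathbb C$. If $\Psi(x)\ne0$ and $\operatorname{sch}X(x)=\operatorname{sch}X(y)$ for all $X\in S_0$, then $y\in Wx$.*

*Proof.* Let $\chi_0=1,\chi_1,\dots,\chi_r$ be characters of $G_{\bar0}$ that generate $\mathbb C[\mathbb T]^W$. The induced $G$-modules have supercharacters $\Psi\chi_i$. Let $S_0$ correspond under (Q2) to their composition factors. The hypothesis gives $\Psi(x)=\Psi(y)\neq0$, and then $\chi_i(x)=\chi_i(y)$ for all $i$. ∎

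**Lemma 7.2.** *$V$ is projective in $\mathcal U$.*

*Proof.* Decompose $\mathcal U$ by the generalized eigenvalues of the operators $\Phi_X$, $X\in S_0$. Let a simple object of highest weight $\mu$ lie in the same summand as $V$. By (Q4) and Lemma 7.1, $\mu+\rho\in W(\lambda+\rho)$. So it is typical, and by Kac's formula its character is $\pm\operatorname{ch}V$. Hence it is $V$ or $\Pi\otimes V$.

A module with only these composition factors is generated by its $\lambda$-weight space. Each homogeneous vector of that space generates a highest weight module with one-dimensional $\lambda$-weight space, which must be simple. So this summand of $\mathcal U$ is semisimple. ∎

Consequently every exact sequence in $\mathcal U$ splits after tensoring with $V$.

### 7.3. Proof of Theorem A

A *word* is a tensor product of members of $S$. Enlarge $S$ so that it contains $\Pi$, $S_0$, and the quantized composition factors of a faithful $G$-module, and so that it is closed under duals. Then the weights of $A=\bigoplus_{X\in S}X$ span $\mathbb X\otimes\mathbb Q$.

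*Step 1: specialization.* Choose weight bases of the modules in $S$. The matrices of the generators are regular at almost all $\zeta$.

Only finitely many degrees $\beta$ act non-trivially on these modules. In those degrees the pairing has its generic rank at almost all $\zeta$, so its radical and the tensors $\Theta_\beta$ specialize. Hence, for almost all $\zeta$, each $X\in S$ specializes to an object $X_\zeta\in\mathcal A_\zeta$. The braidings and duality maps between these objects specialize too. Therefore the operators of *all* $S$-coloured tangles specialize.

Any finite list of morphisms between sums of words also specializes for almost all $\zeta$. Likewise, $\operatorname{End}(V_\zeta)=\mathbb C$ and $\Psi(x_\lambda)|_{v=\zeta}\ne0$ for almost all $\zeta$.

Let $\mathcal T$ consist of the summands of sums of words in the $X_\zeta$, and let $\mathcal A$ consist of their subquotients. The identity $\theta_{X^*}=\theta_X^*$ holds for the $X_\zeta$ by specialization, and it passes to sums, products and subquotients. So $\mathcal A$ is a ribbon category of finite type.

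Theorem B for $(\mathcal A,\mathcal T,V_\zeta)$ gives ribbon functors $\mathcal T\xrightarrow{F}\mathcal C\to\mathcal M$. Let $\bar X\in\mathcal M$ be the image of $X_\zeta$.

*Step 2: $\mathcal M$ is modular over $\mathrm{sVec}$.* The twist on $\mathcal C'$ is an involution. So it suffices to show that $\theta_E=1$ for each simple transparent $E\in\mathcal C$.

On $E\otimes FV_\zeta$, the operator $\Phi_X$ acts by $\operatorname{sch}X(x_\lambda)$, and the twist acts by $\theta_E\,\zeta^{(\lambda,\lambda+2\rho)}$. A simple subobject of $E\otimes FV_\zeta$ is a quotient of $FY$ for some indecomposable $Y\in\mathcal T$.

Each of $\Phi_X$ and $\theta$ has a single eigenvalue on $Y$. By (Q4), these eigenvalues are $\operatorname{sch}X(x_\mu)$ and $\zeta^{(\mu,\mu+2\rho)}$ for some $\mu\in\mathbb X$. Therefore, at $v=\zeta$,
$$\operatorname{sch}X(x_\mu)=\operatorname{sch}X(x_\lambda)\quad(X\in S_0),\qquad\theta_E=\zeta^{(\mu,\mu+2\rho)-(\lambda,\lambda+2\rho)} .$$

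By Lemma 7.1, $x_\mu=x_{\lambda'}$ with $\lambda'=w(\lambda+\rho)-\rho$ for some $w\in W$. Here $\lambda'\in\mathbb X$, since $w\rho-\rho$ lies in the root lattice. So $\nu=\mu-\lambda'$ lies in $\mathbb X$ and satisfies $\zeta^{2(\nu,\mathbb X)}=1$. Since $(\lambda',\lambda'+2\rho)=(\lambda,\lambda+2\rho)$, evenness of $\zeta$ gives
$$\theta_E=\zeta^{2(\lambda',\nu)+(\nu,\nu+2\rho)}=1 .$$

*Step 3: part (1).* Let $X,Y\in S$ and $M=X^*\otimes Y$. Let $\varphi:M\to A^*\otimes A\otimes M$ be the mate of $c_{M,A}c_{A,M}-\mathrm{id}$. In any braided tensor category, the kernel of this map is the largest subobject of $M$ that has trivial double braiding with $A$.

Let $i:M_0\to M$ be this kernel in $\mathcal U$. In the equation $c_{A,M_0}=c_{M_0,A}^{-1}$, compare the components that preserve the weight of each factor. This gives $v^{2(\nu,\nu')}=1$ for all weights $\nu$ of $A$ and $\nu'$ of $M_0$. So $M_0$ has only the weight $0$. It is thus the largest submodule of $M$ that lies in $\mathrm{sVec}$.

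The exact sequence $0\to M_0\to M\to A^*\otimes A\otimes M$ splits after tensoring with $V$. So there are morphisms $p,h$ with
$$\varphi i=0,\qquad p\,(\mathrm{id}_V\otimes i)=\mathrm{id},\qquad(\mathrm{id}_V\otimes i)\,p+h\,(\mathrm{id}_V\otimes\varphi)=\mathrm{id}.$$
These identities specialize for almost all $\zeta$, and $F$ preserves them. Tensoring with $FV_\zeta$ is exact and faithful, so the sequence remains exact in $\mathcal C$.

Hence the largest transparent subobject of $FM_\zeta$ is the super vector space $M_0$. By (5.1), $\operatorname{Hom}_{\mathcal M}(\bar X,\bar Y)=\operatorname{Hom}(M_0^*,R)$. The dimension of this space is the even dimension of $M_0$, which is $\dim\operatorname{Hom}_{\mathcal U}(X,Y)$.

In particular the projective object $\bar V$ has $\operatorname{End}(\bar V)=\mathbb C$. Since $\mathcal M$ is ribbon and unimodular, the head and socle of $\bar V$ are isomorphic. So $\bar V$ is simple.

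*Step 4: parts (2) and (3).* By Step 1, the cut-open link acts on $V_\zeta$, and hence on $\bar V$, by $\langle K\rangle|_{v=\zeta}$. Formula (6.2) gives (2) with $c=\mathsf D^{-1}t(\mathrm{id}_{\bar V})$. This constant is non-zero because $t$ is non-degenerate.

If $\mathfrak g$ has an isotropic root, it has a simple isotropic root $\alpha$, and $(\rho,\alpha)=0$. By Kac's formula, $\operatorname{sch}V$ is divisible by $1-e^{-\alpha}$. So $\dim\bar V=\operatorname{sch}V(x_0)=0$. Simple objects of a semisimple ribbon category have non-zero dimension. This proves (3).

*Step 5: part (4).* By Theorem B(1), the category $\mathcal C$, and hence $\mathcal M$, depends only on $\mathcal T$ and $\mathcal J_{V_\zeta}$. It suffices to change $V$ and to enlarge $S$ separately.

Let $V_1\in S$ be another strongly typical simple module. Then $V_1$ is a summand of $V\otimes V^*\otimes V_1$, and $V$ is a summand of $V_1\otimes V_1^*\otimes V$. Both facts specialize for almost all $\zeta$, so the two ideals agree.

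Now enlarge $S$ by an object $X$. Every simple $G$-module is, up to parity, a composition factor of a tensor product of copies of a faithful module and its dual. By (Q2), every simple object of $\mathcal U$ is therefore a subquotient of a word in $S$. By Lemma 7.2, $X\otimes V$ is a summand of a sum of words in $S$. This specializes for almost all $\zeta$. Then $FX_\zeta$, being a quotient of $F(X_\zeta\otimes V_\zeta\otimes V_\zeta^*)$, already lies in the category $\mathcal C$ generated by $S$. ∎
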